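# Two-sided bounds on the Rayleigh–Bénard attractor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We estimate the global attractor of the two-dimensional Rayleigh–Bénard system with stress-free walls from above and from below. At Prandtl number one, the known exponents of the Rayleigh number for the energy, enstrophy, temperature gradient, palinstrophy and temperature Laplacian are lowered from $1,1,2,3,\frac{14}3$ to $\frac25,\frac7{10},\frac{17}{20},\frac{31}{20},\frac{17}{10}$. For $\mathrm{Pr}\ge \mathrm{Ra}^{2/5}$ the energy and enstrophy bounds are optimal. At each fixed Prandtl number we prove the existence of steady rolls with $\mathrm{Nu}\simeq \mathrm{Ra}^{1/3}$, as predicted by matched asymptotics. The optimal energy exponent therefore lies between $\frac13$ and $\frac25$.

## 1. Introduction

Foias, Manley and Temam [6] estimated the attractor of two-dimensional convection between no-slip walls, with bounds exponential in the parameters. For stress-free walls, Cao, Jolly, Titi and Whitehead [1] obtained algebraic bounds and asked how sharp they are. We improve each of their bounds and prove lower bounds. The table lists the exponents of $\mathrm{Ra}$ for the maximum over the attractor when $\mathrm{Pr}=1$.

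| Quantity | Upper bound in [1] | Upper bound here | Lower bound here |
|---|---|---|---|
| $\lVert u\rVert_2^2$ | $1$ | $2/5$ | $1/3$ |
| $\lVert\nabla u\rVert_2^2$ | $1$ | $7/10$ | $1/2$ |
| $\lVert\nabla\theta\rVert_2^2$ | $2$ | $17/20$ | $1/2$ |
| $\lVert\Delta u\rVert_2^2$ | $3$ | $31/20$ | $1$ |
| $\lVert\Delta\theta\rVert_2^2$ | $14/3$ | $17/10$ | $1$ |

Most related work concerns long-time averages. Whitehead and Doering [16] proved that the Nusselt number satisfies $\mathrm{Nu}\lesssim\mathrm{Ra}^{5/12}$. Ding, Jin, Li and Wen [3] recently reached $\mathrm{Ra}^{2/5}$ by using the fourth moment of the vorticity. Such results do not give the size of the attractor. For instance, at $\mathrm{Pr}=1$ the mean enstrophy of every solution is $O(\mathrm{Ra}^{2/5})$ by [3], while its maximum on the attractor is at least of order $\mathrm{Ra}^{1/2}$. The uniform-in-time $L^p$ vorticity bounds of [4] have the same order as the enstrophy bound of [1].

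The upper bounds are proved in Section 4. The fourth-moment balance and the form of the near-wall estimate are due to [3], and the localization of the heat flux follows [13]. We combine them into a Lyapunov functional that bounds the energy and the $L^4$ norm of the vorticity at every instant. The higher norms then follow by interpolating against $L^\infty$ for the temperature and $L^4$ for the vorticity. Section 5 records the consequence for data assimilation.

In Section 6 we follow the unstable manifold of the conduction state by a series of the type used by Grenier [8], with estimates uniform in the parameters. This shows that the energy and enstrophy bounds are optimal for $\mathrm{Pr}\ge\mathrm{Ra}^{2/5}$.

In Section 7 we construct steady rolls with $\mathrm{Nu}\simeq\mathrm{Ra}^{1/3}$. They were derived formally by Chini and Cox [2] and computed in [15]. The lack of a rigorous lower bound is noted in [3] and in [7], where a stochastically forced model is treated. We know of no earlier proof that the unforced system has solutions whose Nusselt number grows with $\mathrm{Ra}$.

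We have not determined the optimal bounds in all cases. At fixed $\mathrm{Pr}$ the natural conjecture is that the largest energy has order $\mathrm{Ra}^{1/3}$, and we prove only its lower half. The other gaps in the table also remain open.

## 2. Preliminaries

In the scaling of [1], the system on $\Omega_0=(0,L)\times(0,1)$ is
$$
\partial_tu-\nu\Delta u+u\cdot\nabla u+\nabla p=\theta e_2,\qquad \nabla\cdot u=0,\qquad
\partial_t\theta-\kappa\Delta\theta+u\cdot\nabla\theta=u_2. \tag{2.1}
$$
All fields are $L$-periodic in $x_1$, and $u_2=\partial_2u_1=\theta=0$ at $x_2=0,1$. We set $\mathrm{Ra}=1/(\nu\kappa)$ and $\mathrm{Pr}=\nu/\kappa$, so that $\nu^{-2}=\mathrm{Ra}/\mathrm{Pr}$. Extending $u_1$ evenly and $u_2,\theta$ oddly in $x_2$ gives a periodic problem on $\Omega=(0,L)\times(-1,1)$.

### 2.1. Norms and the attractor

Let $\langle f\rangle$ be the mean over $\Omega_0$, let $\bar f(x_2)$ be the horizontal mean, and let $\|f\|_p=\langle|f|^p\rangle^{1/p}$. Our squared $L^2$ norms are those of [1] divided by $|\Omega|$. We write $f\lesssim g$ for $f\le Cg$, and $f\simeq g$ if also $g\lesssim f$. The constant is absolute unless stated otherwise.

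By [1], for each value $\alpha$ of the conserved mean $\langle u_1\rangle$ there is a global attractor $\mathcal A_\alpha$. It consists of the values of the solutions that are defined and bounded for all $t\in\mathbb R$. These solutions are bounded in every Sobolev space. Galilean invariance gives $\mathcal A_\alpha=\mathcal A_0+(\alpha e_1,0)$, so we take $\alpha=0$ in the proofs.

Then $u=\nabla^\perp\psi=(\partial_2\psi,-\partial_1\psi)$ with $\psi=0$ on the walls. The vorticity $\omega=-\Delta\psi$ also vanishes there, and
$$
\partial_t\omega+u\cdot\nabla\omega-\nu\Delta\omega=\partial_1\theta. \tag{2.2}
$$
We abbreviate
$$
z=\|\nabla u\|_2^2=\|\omega\|_2^2,\quad q=\|\Delta u\|_2^2=\|\nabla\omega\|_2^2,\quad \vartheta=\|\nabla\theta\|_2^2,\quad \eta=\|\Delta\theta\|_2^2 .
$$

### 2.2. Inequalities

The following hold with constants independent of $L$.

- The Poincaré inequality $\pi\|f\|_2\le\|\nabla f\|_2$ holds if $f$ vanishes on the walls. In particular $\pi^2\|u\|_2^2\le z$.
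- The Calderón–Zygmund inequality gives $\|\nabla u\|_4\lesssim\|\omega\|_4$.
- For periodic $f$, one integration by parts and Hölder's inequality give
$$
\|\nabla f\|_r^2\le C_r\|f\|_{p_1}\|\nabla^2f\|_{p_2},\qquad \frac2r=\frac1{p_1}+\frac1{p_2},\quad 2\le r<\infty. \tag{2.3}
$$

We also use the following fact without comment. If $y$ is bounded on $\mathbb R$ and $y'\le-F(y)$, where $F$ is continuous and positive on $(y_*,\infty)$, then $y\le y_*$. Otherwise $y$ would be unbounded backward in time.

## 3. Statement of results

**Theorem 3.1.** *Let $\mathrm{Ra}\ge1$, let $\mathrm{Pr}$ and $L$ be arbitrary, and put*
$$
U^2=\min\Big\{\frac{\mathrm{Ra}}{\mathrm{Pr}},\ 1+\frac{\mathrm{Ra}^{2/5}}{\mathrm{Pr}}\Big\},\qquad W^2=\frac U\nu .
$$
*Every $(u,\theta)\in\mathcal A_\alpha$ satisfies, with absolute constants,*
$$
\|u-\alpha e_1\|_2^2\lesssim U^2,\qquad \|\nabla u\|_2^2\le\|\omega\|_4^2\lesssim W^2, \tag{3.1}
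$$
$$
\|\nabla\theta\|_2^2\lesssim\frac W\kappa,\qquad \|\Delta u\|_2^2\lesssim\frac{W^3}{\nu}+\frac1{\nu^2},\qquad \|\Delta\theta\|_2^2\lesssim\frac{W^2}{\kappa^2}. \tag{3.2}
$$

Since $U,W\le1/\nu$, none of these bounds has larger order than its counterpart in [1], at any Prandtl number.

**Theorem 3.2.** *Let $\mathrm{Pr}\ge1$ and $\mathrm{Ra}\ge \mathrm{Ra}_0(L)$. With constants depending only on $L$, some point of $\mathcal A_0$ satisfies*
$$
\|u\|_2^2\gtrsim\frac1{(1+\nu)^2},\qquad \|\nabla u\|_2^2\gtrsim\frac1{\nu(1+\nu)},\qquad \|\Delta u\|_2^2\gtrsim\frac1{\nu^2},
$$
*and some point satisfies $\|\nabla\theta\|_2^2\gtrsim\mathrm{Ra}^{1/2}$ and $\|\Delta\theta\|_2^2\gtrsim\mathrm{Ra}$.*

If $\mathrm{Pr}\ge\mathrm{Ra}^{2/5}$, then $U\simeq1/(1+\nu)$, and the two theorems combine as follows.

**Corollary 3.3.** *If $\mathrm{Ra}\ge\mathrm{Ra}_0(L)$ and $\mathrm{Pr}\ge\mathrm{Ra}^{2/5}$, then, with constants depending only on $L$,*
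$$
\max_{\mathcal A_0}\|u\|_2^2\simeq\min\Big\{1,\frac{\mathrm{Ra}}{\mathrm{Pr}}\Big\},\qquad
\max_{\mathcal A_0}\|\nabla u\|_2^2\simeq\min\Big\{\Big(\frac{\mathrm{Ra}}{\mathrm{Pr}}\Big)^{1/2},\frac{\mathrm{Ra}}{\mathrm{Pr}}\Big\}.
$$
*If $\mathrm{Pr}\ge\mathrm{Ra}$, then also $\max_{\mathcal A_0}\|\Delta u\|_2^2\simeq\mathrm{Ra}/\mathrm{Pr}$.*

**Theorem 3.4.** *Fix $L$ and $\mathrm{Pr}$. For every sufficiently large $\mathrm{Ra}$, the attractor $\mathcal A_0$ contains a steady pair of counter-rotating rolls with*
$$
\|u\|_2^2\simeq\mathrm{Ra}^{1/3},\qquad \mathrm{Nu}:=1+\kappa^{-1}\langle u_2\theta\rangle\simeq\mathrm{Ra}^{1/3}.
$$
*The constants depend only on $L$ and $\mathrm{Pr}$.*

## 4. A priori estimates

We prove Theorem 3.1 along a solution in $\mathcal A_0$.

### 4.1. $L^\infty$ bound on temperature

On $\Omega_0$ the function $T=\theta+\frac12-x_2$ solves $\partial_tT+u\cdot\nabla T=\kappa\Delta T$, with boundary values $\pm\frac12$. Each of the quantities $y=\|(\pm T-\frac12)_+\|_2^2$ satisfies $y'\le-2\pi^2\kappa y$, and so vanishes. Thus
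$$
|T|\le\tfrac12,\qquad|\theta|\le1 . \tag{4.1}
$$

### 4.2. Energy and enstrophy

Put $Y=\|\omega\|_4^4$ and $D=\|\nabla(\omega^2)\|_2^2\ge\pi^2Y$. We first show that
$$
\big(\overline{u_2^2}(y)\big)^{1/2}\le5y\,(zD)^{1/6},\qquad 0\le y\le 1. \tag{4.2}
$$
We have $\Delta u_2=\partial_1\omega$. For $k>0$, the Dirichlet Green function $G_k$ of $k^2-\partial_y^2$ on $(0,1)$ satisfies
$$
0\le kG_k(y,y')\le\tfrac12\big(e^{-k|y-y'|}-e^{-k(y+y')}\big)\le y/y'.
$$
The last step is clear for $y'\le2y$. For $y'>2y$, bound the middle term by $kye^{-ky'/2}$.

Let $g=\overline{\omega^2}$. Then $g(0)=0$, $\int_0^1g=z$ and $\int_0^1(g')^2\le D$, so $g(y')\le(y'D)^{1/2}$. The Parseval and Minkowski inequalities give, for any $h>0$,
$$
\big(\overline{u_2^2}(y)\big)^{1/2}\le y\int_0^1\frac{g(y')^{1/2}}{y'}\,dy'\le y\big(4(hD)^{1/4}+(z/h)^{1/2}\big).
$$
The choice $h=z^{2/3}D^{-1/3}$ proves (4.2).

Next let $\delta=\mathrm{Ra}^{-2/5}$, $\tau(x_2)=x_2-\min\{x_2/\delta,1\}$ and $P=\langle\tau T\rangle$. Then $|P|\le\frac12$. Since $\tau$ vanishes on the walls, $P'=\langle\tau'(u_2T-\kappa\partial_2T)\rangle$. Hence, by (4.1) and (4.2),
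$$
\langle u_2T\rangle-P'=\frac1\delta\int_0^\delta\overline{u_2T}\,dx_2+\frac\kappa\delta\Big(\frac12-\bar T(\delta)\Big)-\kappa\le\frac54\delta(zD)^{1/6}+\frac\kappa\delta. \tag{4.3}
$$
The energy balance is $\frac12\frac d{dt}\|u\|_2^2+\nu z=\langle u_2T\rangle$. Multiplying (2.2) by $4\omega^3$ gives
$$
Y'+3\nu D=-12\langle T\omega^2\partial_1\omega\rangle\le3(zD)^{1/2},
\quad\text{so}\quad Y'+\frac32\nu D\le\frac{3z}{2\nu}. \tag{4.4}
$$

Now define
$$
H=\tfrac12\|u\|_2^2+\tfrac13\nu^2Y-P,\qquad X=z+\nu^2D .
$$
Combining these three relations and using Young's inequality, we find
$$
H'+\frac\nu2X\le\frac54\delta\nu^{-1/3}X^{1/3}+\frac\kappa\delta\le\frac\nu4X+\frac{C\delta^{3/2}}\nu+\frac\kappa\delta .
$$
The last two terms both have order $\kappa\mathrm{Ra}^{2/5}$. The Poincaré inequality gives $X\ge4(H-\frac12)$. Therefore $H'+\nu(H-\frac12)\lesssim\kappa\mathrm{Ra}^{2/5}$, and
$$
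\|u\|_2^2+\nu^2Y\lesssim1+\mathrm{Ra}^{2/5}/\mathrm{Pr}.
$$
Also, (4.4) with $z\le Y^{1/2}$ and $D\ge\pi^2Y$ gives $Y^{1/2}\le(\pi\nu)^{-2}$. Hence $\|u\|_2^2+\nu^2Y\lesssim\nu^{-2}$ as well. This proves (3.1), and in particular $\|\nabla u\|_4\lesssim W$.

We note that $W\ge\kappa$. Indeed $U^2\ge\min\{\nu^{-2},\kappa/\nu\}$, so $(W/\kappa)^4\ge\mathrm{Ra}^3\ge1$.

### 4.3. The temperature gradient

By (2.3) and (4.1), $\|\nabla\theta\|_4^2\lesssim\eta^{1/2}$ and $\vartheta^2\le\eta$. Testing the temperature equation with $-\Delta\theta$ gives
$$
\tfrac12\vartheta'+\kappa\eta\le\|\nabla u\|_2\|\nabla\theta\|_4^2+\|u\|_2\eta^{1/2}\lesssim W\eta^{1/2}.
$$
Thus $\vartheta'+\kappa\vartheta^2\lesssim W^2/\kappa$, and $\vartheta\lesssim W/\kappa$.

### 4.4. The palinstrophy

Let $k=1/(\nu W)$, so that $(W/\nu)^{1/2}=(kW^2)^{1/2}\le k+W^2$. We shall find $\Gamma$ such that
$$
\partial_t\Gamma+u\cdot\nabla\Gamma-\nu\Delta\Gamma=f,\qquad \|\Gamma\|_4\lesssim W,\qquad \|f\|_2\lesssim k+W^2,\qquad \|\nabla(\omega-\Gamma)\|_2\le\nu^{-1}. \tag{4.5}
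$$
If $\mathrm{Pr}\le1$, take $\Gamma=\omega$. Then $\|f\|_2\le\vartheta^{1/2}\lesssim(W/\nu)^{1/2}$.

If $\mathrm{Pr}>1$, we adapt the change of unknown in [9]. Let $R=\partial_1(k^2-\Delta)^{-1}$ and $\Gamma=\omega-\nu^{-1}R\theta$. Then
$$
f=k^2R\theta-\nu^{-1}\big(\kappa R\Delta\theta+Ru_2+[u\cdot\nabla,R]\theta\big).
$$
The operator $R$ is convolution over $\mathbb R^2$ with a derivative $\mathcal K$ of a Bessel kernel. By scaling, $\int(|\mathcal K|+|y||\nabla\mathcal K|)\,dy\lesssim1/k$. Since $\nabla\cdot u=0$,
$$
[u\cdot\nabla,R]\theta(x)=\int\nabla\mathcal K(y)\cdot\big(u(x)-u(x-y)\big)\,\theta(x-y)\,dy .
$$
It follows from (4.1) that $\|R\theta\|_\infty\lesssim1/k=\nu W$ and $\|Ru_2\|_2+\|[u\cdot\nabla,R]\theta\|_2\lesssim W/k=\nu W^2$. Moreover $\|\nabla R\theta\|_2\le1$, and
$$
\nu^{-1}\kappa\|R\Delta\theta\|_2\le\nu^{-1}\kappa\vartheta^{1/2}\lesssim(W/\nu)^{1/2}.
$$
This proves (4.5).

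Test (4.5) with $-\Delta\Gamma$. By (2.3), $\|\nabla\Gamma\|_{8/3}^2\lesssim W\|\Delta\Gamma\|_2$, so
$$
\frac12\frac d{dt}\|\nabla\Gamma\|_2^2+\nu\|\Delta\Gamma\|_2^2\le\|\nabla u\|_4\|\nabla\Gamma\|_{8/3}^2+\|f\|_2\|\Delta\Gamma\|_2\lesssim(W^2+k)\|\Delta\Gamma\|_2 .
$$
Since $\|\nabla\Gamma\|_2^2\lesssim W\|\Delta\Gamma\|_2$, we obtain $\|\nabla\Gamma\|_2^2\lesssim W(W^2+k)/\nu$. Hence $q\lesssim W^3/\nu+\nu^{-2}$.

### 4.5. A bound on $\|\Delta\theta\|_2$

Let $\eta_1=\|\nabla\Delta\theta\|_2^2$. By (4.1), $\eta^{3/2}\le\eta_1$. By (2.3),
$$
\|\nabla\theta\|_6^2\lesssim\|\nabla^2\theta\|_3,\qquad \|\nabla^2\theta\|_3^2\lesssim\|\nabla\theta\|_6\,\eta_1^{1/2}.
$$
Hence $\|\nabla\theta\|_6\lesssim\eta_1^{1/6}$ and $\|\nabla^2\theta\|_3\lesssim\eta_1^{1/3}$. Apply $\Delta$ to the temperature equation, test with $\Delta\theta$, and use
$$
\Delta(u\cdot\nabla\theta)=u\cdot\nabla\Delta\theta+\partial_j(\partial_ju\cdot\nabla\theta)+\partial_ju\cdot\nabla\partial_j\theta .
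$$
The result is
$$
\tfrac12\eta'+\kappa\eta_1\lesssim z^{1/2}\eta_1^{1/2}+\|\nabla u\|_3\big(\|\nabla\theta\|_6\eta_1^{1/2}+\|\nabla^2\theta\|_3^2\big)\lesssim W\big(\eta_1^{1/2}+\eta_1^{2/3}\big).
$$
As $W\ge\kappa$, Young's inequality gives $\eta'+\kappa\eta^{3/2}\lesssim W^3/\kappa^2$. Thus $\eta\lesssim W^2/\kappa^2$, which completes the proof of Theorem 3.1. ∎

## 5. Implications for data assimilation

Farhat, Lunasin and Titi [5] proved that nudging with the horizontal velocity alone recovers the solution. In the form quoted in [1], and for fixed $L$, the nudging parameter must exceed a multiple of
$$
K_1=\kappa^{-1}+\nu^{-1}\kappa^{-2}+\nu^{-1}\max q .
$$
For convergence of the temperature in $H^1$, it must exceed a multiple of $K_2=K_1+\kappa^{-1}\max(\vartheta\eta)$. At $\mathrm{Pr}=1$, the bounds in [1] give $K_1=O(\mathrm{Ra}^{7/2})$ and $K_2=O(\mathrm{Ra}^{43/6})$. Theorem 3.1 gives $K_1=O(\mathrm{Ra}^{41/20})$ and $K_2=O(\mathrm{Ra}^{61/20})$.

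## 6. Sharpness: the unstable manifold

**Proposition 6.1.** *Let $\kappa\le\nu$, and let $k\in\frac{2\pi}L\mathbb N$ satisfy $k\ge\pi$ and $k^4\le\mathrm{Ra}/20$. There are a point of $\mathcal A_0$ and a wave vector $\xi^*=(k',\pi)$, $k'\ge k$, at which the Fourier coefficients satisfy*
$$
|\hat u(\xi^*)|\gtrsim(1+\nu k^2)^{-1},\qquad|\hat\theta(\xi^*)|\gtrsim1 .
$$

*Proof.* We work in the invariant class where $u_1$ is odd in $x_1$ and $u_2,\theta$ are even in $x_1$. In this class $\hat u(\xi)=0$ if $\xi_1\xi_2=0$, and $\hat\theta(\xi)=0$ if $\xi_2=0$. Write (2.1) as $V'=\mathcal LV-\mathcal B(V,V)$, where $V=(u,\theta)$.

On a mode with $\xi_1\xi_2\ne0$, the operator $\mathcal L$ acts on the velocity amplitude and the temperature by the matrix
$$
\begin{pmatrix}-\nu|\xi|^2&\gamma\\ \gamma&-\kappa|\xi|^2\end{pmatrix},\qquad\gamma=\frac{|\xi_1|}{|\xi|}.
$$
Its top eigenvalue $\sigma(\xi)\le1$ is the larger root of $(\sigma+\nu|\xi|^2)(\sigma+\kappa|\xi|^2)=\gamma^2$. For $\sigma_0=\frac1{20}(1+\nu k^2)^{-1}$ we have $(\sigma_0+2\nu k^2)(\sigma_0+2\kappa k^2)<\frac12$. Hence $\sigma(k,\pi)\ge\sigma_0$.

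Let $\sigma\ge\sigma_0$ be the maximum of $\sigma(\xi)$ over $\xi\in k\mathbb Z\times\pi\mathbb Z$ with $\xi_1\xi_2\neq0$. By monotonicity in $|\xi_2|$, it is attained at some $\xi^*=(k',\pi)$ with $k'\ge k$. We now restrict to the lattice $k'\mathbb Z\times\pi\mathbb Z$ and use the norm
$$
\|V\|=\sum_\xi\big(\sigma^{-1}|\hat u(\xi)|+|\hat\theta(\xi)|\big).
$$

*The resolvent.* Let $n\ge2$. On a mode with $\xi_1\ne0$, the maximality of $\sigma$ shows that $n\sigma-\mathcal L$ has determinant at least $(n-1)\sigma M$, where $M=(n+1)\sigma+(\nu+\kappa)|\xi|^2$. The diagonal entries of its inverse are therefore at most $1/((n-1)\sigma)$. The off-diagonal entries are at most $1/((n-1)\sigma M)$. Since $\sigma M\ge\sigma_0(\sigma_0+\nu k^2)\gtrsim1$, we get
$$
\|(n\sigma-\mathcal L)^{-1}\|\lesssim\frac1{n\sigma}. \tag{6.1}
$$
On modes with $\xi_1=0$ this estimate is immediate.

*The bilinear term.* Say that $V$ has degree $n$ if its frequencies $(jk',l\pi)$ satisfy $|j|,|l|\le n$. In that case incompressibility gives $k'|\hat u_1|\le\pi n|\hat u_2|$. If $V$ and $\tilde V$ have degrees $n$ and $\tilde n$, it follows that
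$$
\|\mathcal B(V,\tilde V)\|\le2\pi\sigma\, n\tilde n\,\|V\|\|\tilde V\|. \tag{6.2}
$$
The constant does not depend on $k'$.

*The series.* Let $V_1$ be the eigenfunction for $\sigma$ with temperature proportional to $\cos k'x_1\sin\pi x_2$ and $\|V_1\|=1$. Define $V_n$, of degree $n$, by
$$
(n\sigma-\mathcal L)V_n=-\sum_{i+j=n}\mathcal B(V_i,V_j).
$$
Since $\sum_{i+j=n}(ij)^{-2}\lesssim n^{-2}$, induction with (6.1) and (6.2) gives $\|V_n\|\le C_1^{n-1}n^{-3}$, with $C_1$ absolute. Thus $V(t)=\sum_ne^{n\sigma t}V_n$ is a smooth solution while $C_1e^{\sigma t}<1$. It tends to zero as $t\to-\infty$, and its forward continuation is bounded. Hence it lies in $\mathcal A_0$.

For $V_1$, the ratio $|\hat u(\xi^*)|/|\hat\theta(\xi^*)|$ equals $(\sigma+\kappa|\xi^*|^2)/\gamma$, with $\gamma\simeq1$. Since $\nu\kappa|\xi^*|^4\le1$ and $\kappa\le\nu$, we have $\kappa|\xi^*|^2\le\min\{1,1/(\nu k^2)\}\lesssim\sigma$. So $|\hat u(\xi^*)|\simeq\sigma$ and $|\hat\theta(\xi^*)|\simeq1$ for $V_1$. When $e^{\sigma t}=\rho$ is a small absolute constant, $\|V(t)-\rho V_1\|\le2C_1\rho^2$. The proposition follows. ∎

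*Proof of Theorem 3.2.* First take the least $k\in\frac{2\pi}L\mathbb N$ with $k\ge\max\{\pi,\frac14\nu^{-1/2}\}$. It is admissible for large $\mathrm{Ra}$, because $\nu^{-2}\le\mathrm{Ra}$. We have $k^2\simeq1+\nu^{-1}$ and $1+\nu k^2\simeq1+\nu$, which gives the velocity bounds. For the temperature bounds, take the least $k\ge\frac14\mathrm{Ra}^{1/4}$. ∎

## 7. Sharpness: steady rolls

In this section $\mathrm{Ra}$ is large, and constants may depend on $L$ and $\mathrm{Pr}$. As predicted in [2], the vorticity of a roll will be almost constant outside a thin boundary layer. The main difficulty lies at the corners of the cell. There the core flow has a logarithmically large strain, and we must show that the boundary layer cannot cancel it.

### 7.1. The fixed point problem

Let $a=L/2$ and $Q=(0,a)\times(0,1)$. After dividing the velocity by $\kappa$, we seek a solution in $Q$ of
$$
-\Delta\psi=\omega,\qquad\nabla^\perp\psi\cdot\nabla T=\Delta T,\qquad \mathrm{Pr}^{-1}\nabla^\perp\psi\cdot\nabla\omega-\Delta\omega=\mathrm{Ra}\,\partial_1T. \tag{7.1}
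$$
The boundary conditions are $\psi=\omega=0$ on $\partial Q$, $T=\frac12-x_2$ on the horizontal sides, and $\partial_1T=0$ on the vertical sides.

Reflect $\psi$ and $\omega$ oddly across all sides. Reflect $\theta=T-\frac12+x_2$ evenly across the vertical sides and oddly across the horizontal ones. This gives a periodic weak solution, which is smooth by elliptic regularity. Then $(\kappa\nabla^\perp\psi,\theta)$ is a steady state of (2.1).

Put
$$
\delta=\mathrm{Ra}^{-1/3},\qquad\Lambda=\log(1/\delta),\qquad\varepsilon=\exp(-\Lambda^{1/8}).
$$
Thus $\varepsilon$ is smaller than every fixed power of $1/\Lambda$ and larger than every fixed positive power of $\delta$. Let $d$ be the distance to $\partial Q$, and $r$ the distance to the nearest corner. Let $K$ be the set of $\zeta\in L^4(Q)$ that are invariant under the half-turn about the centre of $Q$ and satisfy:

- **(K1)** $|\zeta|\le\Lambda^{3/4}\min\{1,(\Lambda r/\delta)^{1/2}\}$ in $Q$;
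- **(K2)** $|\zeta-1|\le\delta$ where $d\,r\ge\delta/\varepsilon$;
- **(K3)** $|\zeta|\le1/\Lambda$ where $r\le\varepsilon^2\delta^{1/2}$ and $d\ge\delta/\varepsilon^4$.

This set is closed and convex, and it contains the indicator function of the region in (K2). The complement of that region has area $O(\Lambda\delta/\varepsilon)$.

Let $I=[B^{-1}\delta^{-2},B\delta^{-2}]$, where the constant $B$ will be fixed later. Given $(A,\zeta)\in I\times K$, solve in turn, with the boundary conditions above,
$$
-\Delta\phi=\zeta,\qquad Av\cdot\nabla T=\Delta T,\qquad\mathcal M\omega=\mathrm{Ra}\,\partial_1T,
$$
where $v=\nabla^\perp\phi$ and $\mathcal M=\frac A{\mathrm{Pr}}v\cdot\nabla-\Delta$. Then $|T|\le\frac12$. By uniqueness, $T$ is odd under the half-turn, and $\phi$ and $\omega$ are even.

Let $\tilde A$ be the value of $\omega$ at the centre. We shall show that
$$
(A,\zeta)\mapsto(\tilde A,\omega/\tilde A) \tag{7.2}
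$$
maps $I\times K$ into itself. The constants in Sections 7.2 and 7.3 do not depend on $B$.

### 7.2. Streamline coordinates

Streamline coordinates are classical for cellular boundary layers; see [12]. We need a version that is uniform up to the corners. Define the increasing function $m(t)=t\log\frac{10(1+a)}{t+\delta}$ on $[0,1+a]$, and set
$$
X_1=\int_{a/2}^{x_1}m(\min\{t,a-t\})\,dt,\qquad X_2=\int_{1/2}^{x_2}m(\min\{t,1-t\})\,dt,\qquad s=\arg(X_1+iX_2).
$$
Then $\nabla s=(-X_2X_1',X_1X_2')/(X_1^2+X_2^2)$. Let $s_1,\dots,s_4$ be the values of $s$ at the corners. Near $\partial Q$ we have $|\nabla^2s|\lesssim\Lambda$, and $|s-s_j|\lesssim r\,m(r)$ for the nearest corner.

**Lemma 7.1.** *There is a constant $h>0$ such that, for all $\zeta\in K$,*
$$
|v|\simeq|\nabla s|\simeq m(r),\qquad v\cdot\nabla s\simeq m(r)^2\qquad\text{in }\{d\le h\}.
$$
*Moreover $\phi\simeq d\,m(r)$ in $Q$.*

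*Proof.* Let $\phi_*$ and $v_*$ correspond to $\zeta\equiv1$. By (K1) and (K2), $\|\zeta-1\|_{L^4}\le\delta^{1/5}$. The $W^{2,4}$ estimate, after odd reflection, gives $|v-v_*|\lesssim\delta^{1/5}$.

Consider the corner at the origin, and let $r_0=\frac12\min\{a,1\}$. For any bounded $\zeta$ and $r=|x|\le r_0/2$ we have the expansion, of the type in [10],
$$
v(x)=\Sigma(r)\,(x_1,-x_2)+O(r\|\zeta\|_\infty),\qquad\Sigma(r)=\frac4\pi\int_{Q\cap\{r<|y|<r_0\}}\zeta(y)\frac{y_1y_2}{|y|^4}\,dy. \tag{7.3}
$$
To see this, reflect $\zeta$ oddly in both variables and take its Newtonian potential over $\{|y|<r_0\}$. This differs from $\phi$ by a harmonic function that is odd in both variables, whose gradient is $O(r\|\zeta\|_\infty)$. The region $|y|<2r$ contributes an error of the same size. For $|y|>2r$, expand $\log|x-y|$ in powers of the complex number $x/y$. Only the even powers $n\ge2$ survive. The power $n=2$ gives the main term, and the others sum to $O(r\|\zeta\|_\infty)$.

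For $\zeta\in K$, compare $\zeta$ with the indicator function of $\{|y|>\delta^{1/2}\}$, using the measure $y_1y_2|y|^{-4}dy$.

- The regions in (K2) and (K3) have measure $O(\Lambda)$, and the two functions differ there by at most $1/\Lambda$.
- The region $|y|\le\delta/\Lambda$ contributes $O(\Lambda^{3/4})$, by (K1).
- The rest lies in $\{|y|\ge\delta/\Lambda,\ d\le\delta/\varepsilon^4\}\cup\{|y|\ge\varepsilon^2\delta^{1/2},\ d|y|\le\delta/\varepsilon\}$. The part of the circle $|y|=\rho$ where $d\le t$ carries measure $\lesssim\min\{1,t/\rho\}^2d\rho/\rho$. So this set has measure $O(\log(1/\varepsilon))=O(\Lambda^{1/8})$.

Consequently
$$
\Sigma(r)=\frac2\pi\log\frac1{\max\{r,\delta^{1/2}\}}+O(\Lambda^{7/8}).
$$
For $r\le\delta^{1/6}$ we use this formula and (7.3). For $r\ge\delta^{1/6}$ we apply (7.3) to $v_*$ and use $|v-v_*|\lesssim\delta^{1/5}$. In both cases $v$ equals $(x_1,-x_2)$ times a factor comparable to $m(r)/r$, plus an error. The error is an arbitrarily small fraction of $m(r)$ when $r\le r_*$, if $r_*$ is a small constant and $\mathrm{Ra}$ is large.

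In the same region $\nabla s=(c_1m(x_1),-c_2m(x_2))$, with factors $c_1,c_2\simeq1$. This proves the estimates on $v$ and $\nabla s$ near the origin. The other corners follow by reflection.

On $\partial Q\cap\{r\ge r_*/2\}$, both $v_*$ and $\nabla s$ are tangent, point counterclockwise, and are bounded below. For $v_*$ this is Hopf's lemma. Uniform continuity extends the estimates to a collar $\{d\le h\}$.

Integrating the normal derivative of $\phi$ from the nearest side gives $\phi\simeq d\,m(r)$ in the collar. Outside it, $\phi\simeq\phi_*\simeq1$. ∎

Choose a constant $h_1>0$ with $\{\phi\le h_1\}\subset\{d<h\}$. For $0<p\le h_1$, each component of $\{\phi=p\}$ is a simple closed curve along which $s$ increases, so it encircles the centre once. There is only one component, since $\phi$ has no critical point in the collar.

Thus $(s,p)=(s,\phi)$ are coordinates on $\{\phi\le h_1\}$, with Jacobian $v\cdot\nabla s$. By Lemma 7.1 the change of variables has bounded distortion. For $b\in\{A,A/\mathrm{Pr}\}$, the equation $bv\cdot\nabla f=\Delta f$ becomes
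$$
b\,\partial_sf=\operatorname{div}(\mathsf a\nabla f),
$$
with $\mathsf a$ measurable, symmetric, bounded and uniformly elliptic. Therefore $f(s+bt,p)$ solves a uniformly parabolic equation in divergence form, with ellipticity constants independent of $b$.

We apply the De Giorgi–Nash theorem [11, Chapter III]. It states that the oscillation of a bounded weak solution on a parabolic cylinder of radius $\rho$ is at most $C(\rho/R)^\beta$ times its oscillation on the cylinder of radius $R\ge\rho$ with the same vertex. Here $C$ and $\beta>0$ depend only on the ellipticity constants. Regard $f$ as periodic in $s\in\mathbb R$, and define boxes with centre $(s_0,p_0)$ by
$$
D_R=\{-AR^2<s-s_0<R,\ |p-p_0|<R,\ p>0\}.
$$
For $R\ge1/A$, these boxes are comparable to the regions swept out by the moving cylinders. Hence
$$
\operatorname{osc}_{D_\rho}f\lesssim(\rho/R)^\beta\operatorname{osc}_{D_R}f,\qquad 1/A\le\rho\le R\le h_1/2,\quad p_0\le h_1/2, \tag{7.4}
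$$
in each of two cases:

- **(i)** $p_0\ge R$;
- **(ii)** $p_0=0$, and on the whole bottom side of $D_R$ either $f$ is constant or $f$ satisfies the Neumann condition.

Case (ii) follows by odd or even reflection.

A box of radius $\rho=3A^{-1/2}$ contains a whole streamline, since $A\rho^2>2\pi$. So (7.4) and the maximum principle give a constant $C_1$ with the following property. If $bv\cdot\nabla f=\Delta f$ in $\{\phi>p\}$, and $p+C_1A^{-1/2}\le h_1/2$, then
$$
\operatorname{osc}_{\{\phi\ge p+C_1A^{-1/2}\}}f\le\tfrac12\operatorname{osc}_{\{\phi>p\}}f. \tag{7.5}
$$

### 7.3. The temperature

Since $T$ is odd under the half-turn, iteration of (7.5) gives
$$
|T|\lesssim e^{-c\sqrt A\,\phi}\quad\text{in }Q. \tag{7.6}
$$
Let $N=\int_Q|\nabla T|^2$. This is comparable, on the collar, to the Dirichlet integral in $(s,p)$. By (7.6), over the whole bottom wall $T$ falls from $\frac12$ to below $\frac14$ within $p\le CA^{-1/2}$. Hence $N\gtrsim\sqrt A$.

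If $\chi\in H^1(Q)$ has the same Dirichlet values as $T$, testing with $T-\chi$ gives
$$
N=\int_Q\nabla T\cdot\nabla\chi-A\int_QT\,v\cdot\nabla\chi .
$$
Take $\chi=g(s)(1-\sqrt A\,p)_+$, where $g$ is a Lipschitz function with the required values $\pm\frac12$. This yields $N\lesssim N^{1/2}A^{1/4}+\sqrt A$. Taking also $\chi=\frac12-x_2$, we conclude that
$$
N\simeq\sqrt A,\qquad A\int_QTv_2=N-a. \tag{7.7}
$$

### 7.4. A uniform bound on the vorticity

From now on constants may depend on $B$, so that $A\simeq\delta^{-2}$.

**Lemma 7.2.** *Fix $c_0>0$, and let $D\subset Q$ be a subdomain. If $f\in H^1_0(D)$ solves $\mathcal Mf=\delta^{-1}\partial_1F$ with $|F|\le F_0e^{-c_0\phi/\delta}$, then $|f|\lesssim\Lambda^{2/3}F_0$.*

*Proof. Step 1.* Fix $x\in D$. Let $G_D\le G$ be the Dirichlet Green functions of $\mathcal M$ in $D$ and in $Q$, evaluated at $x$ and regarded as functions of the source point. Test the equation for $G_D$ with truncations of $G_D$. The drift term vanishes, and
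$$
\int_{\{\lambda<G_D<\lambda'\}}|\nabla G_D|^2=\lambda'-\lambda .
$$
As in [14], the coarea formula and the isoperimetric inequality then give $|\{G_D>\lambda\}|\le|Q|e^{-4\pi\lambda}$. The same holds for $G$. In particular, for measurable $E\subset Q$,
$$
\int_EG\lesssim|E|\log\frac{2|Q|}{|E|}. \tag{7.8}
$$

Write $\delta f(x)=-\int F\,\partial_1G_D$, and split the integral into dyadic bands $\{\lambda<G_D\le2\lambda\}$. A band contributes at most $(\lambda\int_{\text{band}}F^2)^{1/2}$. The bands with $\lambda\le\delta^4$ or $\lambda\ge\Lambda$ contribute $O(\delta^2F_0)$ in total. There are $O(\Lambda)$ other bands. With $e=e^{-c_0\phi/\delta}$, the Cauchy–Schwarz inequality gives
$$
\delta|f(x)|\lesssim F_0\Big[\delta^2+\Big(\Lambda\int_QGe\Big)^{1/2}\Big].
$$
It remains to prove
$$
\int_QGe\lesssim\delta^2\log\Lambda. \tag{7.9}
$$

*Step 2.* We construct a barrier. With a large constant $C_2$, put
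$$
\varrho_j=\operatorname{dist}(s,s_j)+C_2\delta^2,\qquad k(s)=\sum_{j=1}^4\frac1{\varrho_j\log(10/\varrho_j)} .
$$
Then $|k'|\le k/(C_2\delta^2)$ and $k\lesssim1/(\delta^2\Lambda)$. The mean $\bar k$ of $k$ over a period is $O(\log\Lambda)$. Let $\tau(s)$ be periodic with mean zero and $\tau'=k-\bar k$, so that $|\tau|\lesssim\log\Lambda$. Set
$$
g=C_3\log\Lambda-\tau(s),\qquad\Xi=-ge,
$$
where $C_3$ is large. Here $\tau(s)$ is cut off smoothly in the region $h/2<d<h$. In $\{d\ge h/2\}$, both $e$ and $\mathcal M\Xi$ are smaller than any power of $\delta$.

In $\{d<h/2\}$, since $v\cdot\nabla\phi=0$,
$$
\frac{\mathcal M\Xi}e=g\Big(\frac{c_0^2|v|^2}{\delta^2}+\frac{c_0\zeta}\delta\Big)+(k-\bar k)\Big(\frac A{\mathrm{Pr}}v\cdot\nabla s+\frac{2c_0}\delta\nabla s\cdot\nabla\phi-\Delta s\Big)-k'|\nabla s|^2 .
$$
Write $m=m(r)$. Lemma 7.1 and (K1) give
$$
\frac{\delta^2\mathcal M\Xi}e\ge c(g+k)m^2-C\Big(\bar k+\frac k{C_2}+\delta k\Big)m^2-C\delta^2\Lambda k-o(1).
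$$
Choosing $C_2$ and then $C_3$ large, we obtain
$$
\frac{\delta^2\mathcal M\Xi}e\ge c\,km^2-C\delta^2\Lambda k-o(1). \tag{7.10}
$$

Let $E=\{r\le C_4\delta\Lambda^{-1/2}\}$, with $C_4$ large. On $E$, the right side of (7.10) is at least $-C$.

Outside $E$ we have $m^2\gtrsim C_4^2\delta^2\Lambda$, so the first term absorbs the second. There we also have $\max\{r^2,\delta^2\}\lesssim rm$, and $\varrho_j\lesssim rm$ for the nearest corner. Hence $\varrho_j\log(10/\varrho_j)\lesssim m^2$, so that $km^2\gtrsim1$.

Altogether,
$$
\delta^2\mathcal M\Xi\ge c\,e-C\mathbf 1_E-C\delta^2\quad\text{in }Q .
$$
Integrate this against $G$. By the maximum principle, $\int G\,\mathcal M\Xi\le\operatorname{osc}\Xi\lesssim\log\Lambda$. By (7.8), $\int_EG\lesssim\delta^2$ and $\int_QG\lesssim1$. This proves (7.9). ∎

Put $w=\delta^2\omega$, so that $\mathcal Mw=\delta^{-1}\partial_1T$. By (7.6) and Lemma 7.2, $|w|\lesssim\Lambda^{2/3}$.

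Rescale the region $r\le2\delta/\Lambda$ at a corner to unit size. By Lemma 7.1 the rescaled drift is bounded, and the rescaled source is the derivative of a bounded function. After odd reflection, the interior $W^{1,4}$ estimate gives a $C^{1/2}$ bound. Since $w$ vanishes at the corner,
$$
|w|\lesssim\Lambda^{2/3}\min\{1,(\Lambda r/\delta)^{1/2}\}. \tag{7.11}
$$

### 7.5. The core

Split $T$ into its restrictions to $\{\phi\le\delta\Lambda^2\}$ and $\{\phi>\delta\Lambda^2\}$, and split $w$ accordingly. By (7.6) and Lemma 7.2, the second part of $w$ is $O(\delta^{10})$. The first part is $O(\Lambda^{2/3})$ and solves the homogeneous equation in $\{\phi>\delta\Lambda^2\}$. Applying (7.5) about $c\Lambda^2$ times shows that its oscillation on $\{\phi\ge2\delta\Lambda^2\}$ is $O(\delta^{10})$. Since $\phi\gtrsim d\,r$, we get
$$
|w-\delta^2\tilde A|\le\delta^2\quad\text{where }d\,r\ge\delta/\varepsilon. \tag{7.12}
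$$

Test the equation for $\omega$ with $\phi$. The drift term vanishes, and (7.7) gives
$$
\int_Q\omega\zeta=\mathrm{Ra}\int_QTv_2=\frac{\mathrm{Ra}\,(N-a)}A .
$$
By (K1), (K2), (7.11) and (7.12), the left side equals $a\tilde A+o(\delta^{-2})$. Thus, for large $\mathrm{Ra}$,
$$
c\,(\delta^2A)^{-1/2}\le\delta^2\tilde A\le C\,(\delta^2A)^{-1/2},
$$
where $c$ and $C$ come from (7.7) and do not depend on $B$. We fix $B\ge\max\{C^2,c^{-2}\}$. Then $\tilde A\in I$. By (7.11) and (7.12), the function $\omega/\tilde A=w/(\delta^2\tilde A)$ satisfies (K1) and (K2).

### 7.6. The corners

To prove (K3), we follow a streamline upstream from the corner until it is close to a single wall.

We first record an estimate on boxes. Suppose that $R,p_0\le\delta$, that $\varepsilon^2R\ge1/A$, and that $D_R$ satisfies (i) or (ii) for $T$. Then
$$
\operatorname{osc}_{D_{\varepsilon^2R}}w\lesssim\Lambda^{2/3}\varepsilon^\beta. \tag{7.13}
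$$
Indeed, by (7.4), $T$ is within $C\varepsilon^\beta$ of a constant $T_0$ on $D=D_{\varepsilon R}$. This box has length less than $2\pi$ in $s$, so it is a subdomain of $\{\phi\le2\delta\}$. Write $w=f+\tilde f$ on $D$, where $f\in H_0^1(D)$ and $\mathcal Mf=\delta^{-1}\partial_1(T-T_0)$. Lemma 7.2 gives $|f|\lesssim\Lambda^{2/3}\varepsilon^\beta$. The function $\tilde f$ is $O(\Lambda^{2/3})$, solves $\mathcal M\tilde f=0$, and in case (ii) vanishes on the wall. Applying (7.4) to $\tilde f$ proves (7.13).

Now let $x$ lie in the region of (K3), near the corner $s_j$, and let $(s_*,p_*)$ be its coordinates. By Lemma 7.1, $p_*\simeq d\,r\Lambda$, and we have $|s_*-s_j|\lesssim r^2\Lambda$. Since $\delta/\varepsilon^4\le d\le r\le\varepsilon^2\delta^{1/2}$, it follows that
$$
p_*\le\varepsilon^3\delta,\qquad Ap_*\ge\varepsilon^{-7},\qquad|s_*-s_j|\le\varepsilon^7Ap_*^2. \tag{7.14}
$$
Put $s'=s_*-\frac12\varepsilon^4Ap_*^2$. Applying (7.13) with centre $(s_*,p_*)$ and $R=p_*$, which is case (i), gives
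$$
|w(s_*,p_*)-w(s',p_*)|\lesssim\Lambda^{2/3}\varepsilon^\beta .
$$

Next take the centre $(s',0)$ and $R=2p_*/\varepsilon^2$. By (7.14),
$$
R\le\tfrac14\varepsilon^4Ap_*^2\le s_j-s'\ll1,\qquad AR^2\lesssim\varepsilon^2 .
$$
So the bottom side of $D_R$ lies in the single wall that precedes the corner, and (ii) holds for $T$. The box $D_{\varepsilon^2R}$ contains $(s',p_*)$, and $w$ vanishes on its bottom side. Hence (7.13) gives $|w(s',p_*)|\lesssim\Lambda^{2/3}\varepsilon^\beta$.

Therefore $|w(x)|\lesssim\Lambda^{2/3}\varepsilon^\beta=o(1/\Lambda)$, and $\omega/\tilde A$ satisfies (K3).

### 7.7. Proof of Theorem 3.4

We have shown that (7.2) maps the closed convex set $I\times K\subset\mathbb R\times L^4(Q)$ into itself. Fix $\mathrm{Ra}$. Convergence of $\zeta$ in $L^4$ implies uniform convergence of $v$. It follows that $T$ converges in $H^1$ and $\omega$ converges in $H^2\subset C(\bar Q)$. Also $\omega$ stays bounded in $H^2$. The map is therefore continuous and compact, and Schauder's theorem gives a fixed point.

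At the fixed point $\omega=A\zeta$, so $\psi=A\phi$ solves (7.1), and $\psi>0$ in $Q$. The resulting steady state of (2.1) belongs to $\mathcal A_0$. Since $A\simeq\mathrm{Ra}^{2/3}$, Lemma 7.1 and (7.7) give
$$
\|u\|_2^2\simeq\kappa^2A^2\simeq\mathrm{Ra}^{1/3},\qquad\mathrm{Nu}=N/a\simeq\sqrt A\simeq\mathrm{Ra}^{1/3}.\qquad∎
$$
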